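\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\cU{{\mathcal U}}
\def\bv{{\mathbf v}}
\def\La{\Lambda}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Hom}{Hom}

\title{Partially hyperbolic diffeomorphisms with one-dimensional center:
non-uniform hyperbolicity is $C^r$-dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that, for every $2\le r\le\infty$, a $C^r$-open and dense set of volume preserving partially hyperbolic diffeomorphisms with one-dimensional center have no zero Lyapunov exponent. This holds on every closed manifold and in every isotopy class. The main idea is to show that the center exponent can be differentiated with respect to the diffeomorphism, although the invariant bundles are only H\"older, and that at a critical point the center Jacobian is cohomologous to a constant. In dimension $3$, it follows that the conservative transitive anomalous examples are never critical points.

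\medskip
\noindent\textbf{Keywords:} Partially hyperbolic diffeomorphisms, Lyapunov exponents, non-uniform hyperbolicity, rigidity.
\end{abstract}

\section{Introduction}

A partially hyperbolic diffeomorphism contracts some directions, expands others, and leaves a center direction about which little is assumed. Much of the theory consists in obtaining results in spite of this lack of information.

Two programs have been very successful when the center is one-dimensional. The first concerns ergodicity, which is now known to be open and dense among conservative systems \cite{HHU}. The second is the topological classification in dimension $3$. Its expected form changed with the anomalous example of Bonatti, Parwani and Potrie \cite{BPP}, and with the conservative examples that followed \cite{BGP,BGHP}. The larger class of models proposed in \cite{BFP} has now been shown to contain every transitive example on a manifold whose fundamental group has exponential growth \cite{FP}; see also \cite{BM}.

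Neither program says what happens \emph{along} the center. In the classical models, such as time-one maps of Anosov flows, the iterates of a center vector stay bounded. The same is true of the example of \cite[Lemma 9.1]{BPP}. One expects this to be exceptional: for a typical conservative system, center vectors should grow or decay exponentially almost everywhere, so that Pesin theory applies. This is known in the $C^1$ topology. The purpose of this paper is to prove it in the $C^r$ topology for every $r$.

\subsection{Preliminaries}

Let $M$ be a closed connected manifold of dimension $d$, and let $\mu$ be a smooth volume of total mass one. A diffeomorphism $f$ is \emph{partially hyperbolic} if it preserves a continuous splitting $TM=E^s\oplus E^c\oplus E^u$ into non-trivial bundles, and there are a Riemannian metric and continuous positive functions
$$\nu,\hat\nu<1,\qquad \nu<\gamma<\hat\gamma^{-1}<\hat\nu^{-1},$$
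such that unit vectors $v^s,v^c,v^u$ of the three bundles satisfy, at every point,
$$|Df\,v^s|<\nu,\qquad \gamma<|Df\,v^c|<\hat\gamma^{-1},\qquad \hat\nu^{-1}<|Df\,v^u|.$$
By \cite{Go}, this agrees with the pointwise definition that uses an iterate of $f$. We write $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$.

Following \cite{BW}, $f$ is \emph{center bunched} if the functions can be chosen with $\nu,\hat\nu<\gamma\hat\gamma$. This condition is $C^1$-open, passes to $f^{-1}$, and \emph{always holds when $\dim E^c=1$}. The map $f$ is \emph{accessible} if any two points are joined by a path made of finitely many arcs in stable and unstable leaves.

Suppose that $f$ preserves $\mu$. For $*\in\{s,c,u\}$ put
$$J^*=|\det Df|_{E^*}|,\qquad \La^*(f)=\int\log J^*\,d\mu .$$
These three numbers do not depend on the metric, vary continuously with $f$ in the $C^1$ topology, and add up to zero. If $f$ is ergodic and $\dim E^c=1$, then $\La^c(f)$ is its center Lyapunov exponent.

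Shub and Wilkinson \cite{SW} asked whether, for a $C^r$-generic conservative diffeomorphism, the exponents of almost every ergodic component are either all zero or all non-zero. For a partially hyperbolic diffeomorphism with one-dimensional center, this asks whether the center exponent is non-zero.

For $r=1$, Baraviera and Bonatti \cite{BB} showed that $\La^c$ can always be made non-zero, and the general question was settled by Avila, Crovisier and Wilkinson \cite{ACW}. The perturbations used there are not small in the $C^2$ topology.

For $r\geq2$, zero center exponents have been removed from specific models: linear skew products \cite{SW,Ru2} and time-one maps of geodesic flows \cite{Do}. These computations use the regularity of the invariant bundles of the model, which is lost after perturbation. For certain symplectic maps with two-dimensional center there is a $C^r$-density theorem of Marin \cite{Ma}, proved by other methods.

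The closest work to ours is that of Saghin, Valenzuela-Henr\'iquez and V\'asquez \cite{SVV}. Under regularity assumptions on the invariant bundles, they differentiate integrated exponents and show that critical points are rigid. In particular, they determine the critical points among area preserving Anosov diffeomorphisms of $\TT^2$. The idea that criticality should force rigidity comes from their work. As far as we know, $C^r$-density of non-zero center exponents was open for $r\geq 2$, even in dimension $3$.

\subsection{Statements of results}

Our main result answers the question of Shub and Wilkinson for one-dimensional center. It assumes no dynamical coherence, no orientability, and no regularity of the bundles.

\begin{theo}\label{t.main}
Let $r\in\{2,3,\dots,\infty\}$. The space of volume preserving partially hyperbolic $C^r$ diffeomorphisms of $M$ with one-dimensional center contains a $C^1$-open and $C^r$-dense subset whose elements:
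\begin{itemize}
\item are ergodic, and in fact Bernoulli, with respect to $\mu$;
\item have no zero Lyapunov exponent with respect to $\mu$.
\end{itemize}
\end{theo}

It is deduced from the following theorem, in which the center may have any dimension. We denote by $X_t$ the flow of a vector field $X$. Divergences are taken with respect to $\mu$.

\begin{theo}\label{t.critical}
Let $f$ be a volume preserving, center bunched, partially hyperbolic $C^2$ diffeomorphism, and let $*\in\{s,c,u\}$.
\begin{itemize}
\item For every smooth divergence free vector field $X$, the function $t\mapsto\La^*(X_t\circ f)$ is of class $C^1$ near $t=0$.
\item If its derivative at $t=0$ vanishes for every such $X$, then there is a continuous function $p\colon M\to\mathbb R$ with
$$\log J^*=\La^*(f)+p-p\circ f .$$
\end{itemize}
\end{theo}

When the hypothesis of the second item holds, we call $f$ a \emph{critical point} of $\La^*$. Thus a single periodic orbit with the wrong exponent is enough to move the exponent of the volume, to first order, by a smooth perturbation.

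\begin{coro}\label{c.periodic}
Let $r\in\{2,3,\dots,\infty\}$. A volume preserving, center bunched, partially hyperbolic $C^r$ diffeomorphism with a periodic point is a $C^r$-limit of volume preserving diffeomorphisms with $\La^c\neq0$.
\end{coro}

In dimension $3$, criticality singles out the classical models among all transitive systems.

\begin{coro}\label{c.three}
Let $f$ be a transitive, volume preserving, partially hyperbolic $C^2$ diffeomorphism of a closed $3$-manifold. If $f$ is a critical point of $\La^c$, then either $f$ is Anosov, or a finite lift of an iterate of $f$ is topologically conjugate to one of the following:
\begin{itemize}
\item a skew product by circle rotations over a linear Anosov map of $\TT^2$;
\item the time-one map of a topological Anosov flow.
\end{itemize}
\end{coro}

When $\dim E^c\geq2$, our results concern only the sum of the center exponents. We do not address the individual exponents, nor the case without bunching.

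\subsection{Organization of the paper}

Section~\ref{s.informal} outlines the argument. In Section~\ref{s.bundles} we approximate the invariant bundles by $C^1$ bundles. Section~\ref{s.parts} contains the main estimate, which is used in Section~\ref{s.derivative} to differentiate $\La^u$. Theorem~\ref{t.critical} is proved in Section~\ref{s.critical}, Theorem~\ref{t.main} and Corollary~\ref{c.periodic} in Section~\ref{s.removing}, and Corollary~\ref{c.three} in Section~\ref{s.three}.

\section{Informal presentation of the proof}\label{s.informal}

Suppose that $\La^*$ can be differentiated. Its derivative in the direction $X$ should have the form $\int\xi(X)\,d\mu$, for a $1$-form $\xi$ with distributional coefficients. We will find such a form satisfying
$$f^*\xi-\xi=d\log J^* .$$
At a critical point, $\xi$ annihilates all divergence free fields, so it is exact. The equation then says that $\log J^*$ is cohomologous to a constant.

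The difficulty is to construct $\xi$. Formally, the derivative of $\La^u$ is the integral of an expression involving $E^u$ and the derivative of $E^{cs}$ along $X$. Both bundles are only H\"older, and their H\"older exponents may be tiny. However, they are irregular in different directions:
\begin{enumerate}
\item $E^{cs}$ is differentiable along stable leaves;
\item by center bunching, $E^u$ is differentiable in the directions of $E^{cu}$.
\end{enumerate}
We would therefore like to split $X$ along $E^s\oplus E^{cu}$, and integrate by parts so that each derivative falls on the bundle that can bear it. Unfortunately, the two components of $X$ are themselves irregular.

We get around this by expanding the stable component in a series. Its $j$-th term is regular when seen $j$ iterates in the past. The divergence of this term may grow exponentially with $j$, but it only meets the part of $E^u$ that depends on iterates more than $j$ steps in the past. That part is exponentially small, and center bunching says precisely that it wins.

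Integration by parts along stable leaves, with a splitting of the test field that is renewed along the orbit, is familiar from linear response theory and from anisotropic Banach spaces \cite{Ru1,Do,GL}. Here it is applied to the action on a Grassmann bundle. No mixing property is needed.

\section{Approximating the invariant bundles}\label{s.bundles}

Fix $f$ as in Theorem~\ref{t.critical}, and put $\kappa=\hat\nu/\hat\gamma$. There is $\theta<1$ such that
\begin{equation}\label{e.theta}
\nu,\quad \kappa,\quad \nu/\gamma,\quad \kappa/\gamma\ \le\ \theta .
\end{equation}
The bound on $\kappa/\gamma$ is center bunching. After making the three bundles orthogonal and then smoothing the metric, we may assume that
\begin{equation}\label{e.rates}
\begin{gathered}
\|Df|_{E^s(x)}\|<\nu(x),\qquad \|Df^{-1}|_{E^{cu}(fx)}\|<\gamma(x)^{-1},\\
\|Df|_{E^{cs}(x)}\|\,\|Df^{-1}|_{E^u(fx)}\|<\kappa(x).
\end{gathered}
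\end{equation}
A change of metric modifies $\log J^*$ by a continuous coboundary, so it does not affect our statements.

Choose smooth bundles $E_0$, $F_0$ and $W$ close to $E^u$, $E^{cs}$ and $E^{cu}$. Let
$$\cE\subset\Hom(E_0,F_0),\qquad \cF\subset\Hom(F_0,E_0)$$
be the bundles of closed balls of radius $\frac12$. We identify an element of $\cE$ or $\cF$ with its graph, a subspace of $TM$. For $g$ near $f$, consider the graph transforms
$$\Phi_x\colon\cE_x\to\cE_{gx},\qquad \Psi_x\colon\cF_{gx}\to\cF_x,$$
induced by $Dg$ and $Dg^{-1}$.

If we had $g=f$, $E_0=E^u$ and $F_0=E^{cs}$, these maps would be linear, of norm less than $\kappa(x)$. So we can choose the smooth bundles, and a $C^2$-neighborhood $\cU$ of $f$ among volume preserving diffeomorphisms, such that for all $g\in\cU$:
\begin{itemize}
\item $g$ satisfies \eqref{e.rates}, and the $C^2$ norms of $g$ and $g^{-1}$ are uniformly bounded;
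\item $\Phi_x$ and $\Psi_x$ are well defined, and their derivatives $\partial\Phi_x$, $\partial\Psi_x$ have norm at most $\kappa(x)$;
\item the bundles $E^u$ and $E^{cs}$ of $g$ are sections $e_\infty$ of $\cE$ and $h_\infty$ of $\cF$, and $W$ is uniformly transverse to the bundle $E^s$ of $g$.
\end{itemize}

Until the end of Section~\ref{s.derivative}, $g$ is an element of $\cU$ and the invariant bundles are those of $g$. Constants $C$ and $A>1$ are independent of $g$, of the vector fields considered, and of all indices. For a positive function $\alpha$ we write
$$\alpha_n(x)=\alpha(g^{-1}x)\cdots\alpha(g^{-n}x),\qquad\alpha_0=1 .$$

We give $TM$ its Levi-Civita connection, and we give $E_0$ and $F_0$ metric connections. All of them, and the induced ones, are denoted by $\nabla$. For a map defined on $\cE$ or $\cF$, the symbol $\partial$ is the derivative along the fibers. The symbol $\nabla_v$ is the derivative obtained by moving the base point in the direction $v$ and transporting the fiber variable in parallel. The maps $\Phi$ and $\Psi$ are rational in the fiber variable and in $Dg$. Hence $\nabla\Phi$, $\nabla\Psi$, $\partial\nabla\Psi$ and $\partial^2\Psi$ are uniformly bounded.

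Define $C^1$ sections by $e_0=0$, $h_0=0$ and
$$e_{m+1}(gx)=\Phi_x(e_m(x)),\qquad h_{n+1}(x)=\Psi_x(h_n(gx)).$$
Their graphs are the bundles $E_m=g^m_*E_0$ and $F_n=g^{-n}_*F_0$.

\begin{lemm}\label{l.bundles}
Let $x\in M$, $v\in T_xM$ and $j\geq0$. Then:
\begin{enumerate}
\item[(a)] $|e_m(x)-e_j(x)|\le\kappa_j(x)$ and $|h_m-h_j|\le\theta^j$ for $j\le m\le\infty$;
\item[(b)] $|\nabla_ve_j|\le C\sum_{i=1}^j\kappa_i(x)\,|Dg^{-i}v|$;
\item[(c)] if $v\in E^s$, then $|\nabla_vh_j|\le C|v|$ and $|\nabla_v(h_{j+1}-h_j)|\le C\theta^j|v|$;
\item[(d)] $|\nabla e_j|,|\nabla h_j|\le CA^j$.
\end{enumerate}
\end{lemm}

\begin{proof}
Item (a) holds because the fibers are convex, have diameter $1$, and are contracted by $\kappa$. The chain rule gives
\begin{align*}
\nabla_ve_{j+1}&=\partial\Phi(e_j)\,\nabla_{Dg^{-1}v}\,e_j+(\nabla_{Dg^{-1}v}\Phi)(e_j),\\
\nabla_vh_{j+1}&=\partial\Psi(h_j)\,\nabla_{Dg\,v}\,h_j+(\nabla_v\Psi)(h_j),
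\end{align*}
where the right-hand sides involve $e_j$ at $g^{-1}x$ and $h_j$ at $gx$. Induction gives (d). It also gives (b), since $\kappa_{i-1}\le C\kappa_i$.

Let $s_j$ and $\delta_j$ be the suprema of $|\nabla_vh_j|$ and $|\nabla_v(h_{j+1}-h_j)|$ over unit vectors $v\in E^s$. For such vectors $|Dg\,v|\le\theta$. The second formula gives $s_{j+1}\le\theta^2s_j+C$, so $s_j$ is bounded. Subtracting that formula for two consecutive indices, and using (a), we get
$$\delta_j\le\theta^2\delta_{j-1}+C\theta^{j-1}.$$
So $\delta_j/\theta^j$ is bounded, which proves (c).
\end{proof}

\section{Integrating by parts along stable leaves}\label{s.parts}

We use two classical facts about a volume preserving partially hyperbolic $C^2$ diffeomorphism $g$.

First, its stable leaves are $C^2$ submanifolds, and the derivative of $E^s$ along them is bounded, uniformly for $g\in\cU$ \cite{HPS}. Second, in a foliation box, the conditional measures of $\mu$ on the stable plaques have densities $\rho$ with respect to the Riemannian volume of the plaques, and
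$$\frac{\rho(y)}{\rho(x)}=\prod_{i\geq0}\frac{J^s(g^iy)}{J^s(g^ix)}$$
for $x,y$ in the same plaque; see \cite{PS} and \cite[Chapter 11]{BDV}. By the first fact, $\log J^s$ has bounded derivative along stable leaves. Since these leaves are contracted, so does $\log\rho$.

We write $\nabla^s$ for the restriction of $\nabla$ to directions in $E^s$.

\begin{lemm}\label{l.parts}
Let $S$ be a continuous vector field tangent to $E^s$ and uniformly $C^1$ along stable leaves. For every $C^1$ function $\varphi$,
$$\Big|\int S(\varphi)\,d\mu\Big|\le C\int|\varphi|\,\big(|S|+|\nabla^sS|\big)\,d\mu .$$
\end{lemm}

\begin{proof}
Take a smooth partition of unity $(\chi_i)$ subordinate to foliation boxes, and apply the divergence theorem to $\chi_i\varphi\rho S$ in each plaque. The terms containing $S(\chi_i)$ add up to zero. What remains is
$$\int S(\varphi)\,d\mu=-\int\varphi\,\big(\dive^sS+S(\log\rho)\big)\,d\mu,$$
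where $\dive^s$ is the Riemannian divergence in the leaves.
\end{proof}

The next lemma provides the series announced in Section~\ref{s.informal}. For a $C^1$ vector field $X$ we put
$$|X|_1=|X|+|\nabla X|,\qquad \|X\|_{W^{1,1}}=\int|X|_1\,d\mu .$$

\begin{lemm}\label{l.series}
Let $X$ be a $C^1$ vector field. There are continuous vector fields $Z_j$ tangent to $E^s$, and continuous vector fields $Y_m$, such that
$$X=Z_0+\dots+Z_m+Y_m\quad\text{for every }m\geq0,$$
and:
\begin{enumerate}
\item[(a)] $|Dg^{-i}Z_j(x)|\le C\theta^{j-i}\gamma_i(x)^{-1}|X(x)|$ for $0\le i\le j$;
\item[(b)] $|Dg^{-i}Y_m(x)|\le C\gamma_i(x)^{-1}|X(x)|$ for $0\le i\le m$;
\item[(c)] $\big|\int Z_j(\varphi)\,d\mu\big|\le C\int|\varphi|\,\gamma_j^{-1}\,|X|_1\,d\mu$ for every $C^1$ function $\varphi$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $P$ be the projection onto $W$ parallel to $E^s$. It is $C^1$ along stable leaves, with bounded derivative. Define
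$$V_j=P\,g^{-j}_*X,\qquad S_0=(I-P)X,\qquad S_j=(I-P)\,g^{-1}_*V_{j-1}\quad(j\geq1),$$
and put $Y_j=g^j_*V_j$ and $Z_j=g^j_*S_j$.

Since $E^s=\ker P$ is invariant, we have $V_j=P\,g_*^{-1}V_{j-1}$. Therefore $Z_0=X-Y_0$ and $Z_j=Y_{j-1}-Y_j$, which gives the decomposition of $X$. Also, $P\,Dg^{-i}$ vanishes on $E^s$, so \eqref{e.rates} gives
\begin{equation}\label{e.block}
\|P\,Dg^{-i}(z)\|\le C\gamma_i(z)^{-1}.
\end{equation}

We claim that, at the point $y=g^{-j}x$,
\begin{equation}\label{e.S}
\begin{aligned}
|V_j|+|S_j|&\le C\gamma_j(x)^{-1}|X|(x),\\
|\nabla^sV_j|+|\nabla^sS_j|&\le C\gamma_j(x)^{-1}|X|_1(x).
\end{aligned}
\end{equation}
The case $j=0$ is clear. The bounds on $S_j$ follow from those on $V_{j-1}$, because $\gamma$ is bounded above and below. The bound on $|V_j|$ is \eqref{e.block}.

To bound $\nabla^sV_j$ for $j\geq1$, write $B(z)=P(g^{-1}z)\,Dg^{-1}(z)$, so that
$$V_j(y)=B(gy)\,B(g^2y)\cdots B(g^jy)\,X(g^jy).$$
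Differentiate this product along a unit vector $w\in E^s(y)$. The derivative of the $i$-th factor has norm at most $C|Dg^iw|\le C\theta^i$. The blocks of factors on its left and on its right are each either empty or of the form \eqref{e.block}. So this term is at most $C\theta^i\gamma_j(x)^{-1}|X|(x)$. The term in which $X$ is differentiated is at most $C\theta^j\gamma_j(x)^{-1}|\nabla X|(x)$. Summing over $i$ proves the claim.

Now $Dg^{-i}Z_j(x)=Dg^{j-i}S_j(y)$, with $S_j(y)\in E^s$. Its norm is therefore at most
$$C\,\nu_{j-i}(g^{-i}x)\,\gamma_j(x)^{-1}|X(x)|=C\,(\nu/\gamma)_{j-i}(g^{-i}x)\,\gamma_i(x)^{-1}|X(x)|,$$
and (a) follows from \eqref{e.theta}. Item (b) follows from (a) and \eqref{e.S}, because
$$Dg^{-i}Y_m(x)=V_i(g^{-i}x)-\sum_{j=i+1}^mDg^{-i}Z_j(x).$$
Finally, $\int Z_j(\varphi)\,d\mu=\int S_j(\varphi\circ g^j)\,d\mu$ by invariance of $\mu$. Lemma~\ref{l.parts} and \eqref{e.S} then give (c).
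\end{proof}

Let $b=b(x,e)$ be a function on $\cE$ such that $b$ and $\partial b$ are $C^1$. Put
$$\|b\|_s=\sup|\partial b|+\sup|\nabla^s\partial b| .$$
This seminorm sees derivatives in $x$ only along stable leaves. The following is our main estimate.

\begin{prop}\label{p.main}
For every such $b$, every $C^1$ vector field $X$ and every $m\geq0$,
$$\Big|\int\partial b(x,e_m(x))\,\nabla_Xe_m\,d\mu\Big|\le C\,\|b\|_s\,\|X\|_{W^{1,1}} .$$
\end{prop}

\begin{proof}
Assume that $\|b\|_s\le1$, and decompose $X$ as in Lemma~\ref{l.series}. By Lemmas \ref{l.bundles}(b) and \ref{l.series}(b),
$$|\nabla_{Y_m}e_m|\le C\sum_{i=1}^m(\kappa/\gamma)_i\,|X|\le C|X| .$$
This takes care of the contribution of $Y_m$.

Now fix $j\le m$ and let $\varphi(x)=b(x,e_m(x))-b(x,e_j(x))$. By the chain rule,
\begin{equation}\label{e.three}
\partial b(e_m)\nabla_{Z_j}e_m
=Z_j(\varphi)-\big[(\nabla_{Z_j}b)(e_m)-(\nabla_{Z_j}b)(e_j)\big]+\partial b(e_j)\nabla_{Z_j}e_j .
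\end{equation}
We bound the three terms in turn.

By Lemma~\ref{l.bundles}(a), $|\varphi|\le\kappa_j$. So Lemma~\ref{l.series}(c) gives
$$\Big|\int Z_j(\varphi)\,d\mu\Big|\le C\int(\kappa/\gamma)_j\,|X|_1\,d\mu\le C\theta^j\|X\|_{W^{1,1}} .$$

Since $Z_j$ is tangent to $E^s$, the bracket in \eqref{e.three} is at most $|e_m-e_j|\,|Z_j|$. By Lemma~\ref{l.series}(a) with $i=0$, this is at most $C\theta^j|X|$.

By Lemmas \ref{l.bundles}(b) and \ref{l.series}(a), the last term is at most
$$C\sum_{i=1}^j\kappa_i\,\theta^{j-i}\gamma_i^{-1}|X|\le Cj\theta^j|X| .$$

So the contribution of $Z_j$ is at most $C(j+1)\theta^j\|X\|_{W^{1,1}}$, and these bounds are summable.
\end{proof}

\section{The derivative of the unstable exponent}\label{s.derivative}

Let $\bv$ be a tuple of $\dim E^u$ vectors in $T_xM$. For $0\le n\le\infty$, project $\bv$ to $E_0$ parallel to the graph of $h_n$, and let $\omega_n(\bv)$ be the volume of the parallelepiped obtained. If $\bv$ is a basis of $e\in\cE_x$, then
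\begin{equation}\label{e.a}
\log\omega_n(\bv)=\log\omega_0(\bv)+a(h_n(x),e),\qquad a(h,e)=\log\det(I-he).
\end{equation}
As $\|he\|\le\frac14$, the function $a$ is smooth and has bounded derivatives. It is invariant under parallel transport.

Both $g^*\omega_n$ and $\omega_{n+1}$ are volume elements on $TM/F_{n+1}$. Hence
\begin{equation}\label{e.R}
g^*\omega_n=R_n\,\omega_{n+1}
\end{equation}
for a positive $C^1$ function $R_n$. These functions converge uniformly to the positive function $R_\infty$ defined by $g^*\omega_\infty=R_\infty\omega_\infty$. Evaluating this last identity on an orthonormal basis of $E^u$, we get
\begin{equation}\label{e.tau}
\log R_\infty=\log J^u+\tau\circ g-\tau,
\end{equation}
where the continuous function $\tau$ is the value of $\log\omega_\infty$ on such a basis.

For a $C^1$ vector field $X$, not necessarily divergence free, and for finite $m,n$, define
$$\cL_{X,n}(x,e)=\frac d{dt}\Big|_{t=0}\log\omega_n(DX_t\,\bv),\qquad
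T_{m,n}(X)=\int\cL_{X,n}(x,e_m(x))\,d\mu .$$
Here $\bv$ is any basis of $e$; the choice does not matter. We write $T^g_{m,n}$ when the map has to be specified.

\begin{prop}\label{p.limit}
As $m,n\to\infty$, the numbers $T_{m,n}(X)$ converge, uniformly in $g\in\cU$, to a limit $T(X)$. There is an integer $k\geq1$ such that for all $X$, $m$ and $n$:
\begin{enumerate}
\item[(a)] $|T_{m,n}(X)|\le C\|X\|_{W^{1,1}}$;
\item[(b)] $|T_{kn,n}(X)-T(X)|\le C\theta^n\|X\|_{W^{1,1}}$;
\item[(c)] $|T_{m,n}(X)|\le CA^{m+n}\|X\|_{L^1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Differentiating \eqref{e.a} along the flow of $X$ gives
$$\cL_{X,n}(x,e)=Q(x,h_n,e)(X,\nabla X)+\partial_ha(h_n,e)\,\nabla_Xh_n .$$
The first term collects the variation of $\log\omega_0$ and that of the subspace $e$. It is linear in $(X(x),\nabla X(x))$, and its coefficients are smooth in $(x,h,e)$ and independent of $g$. Thus
$$T_{m,n}(X)=\int Q(x,h_n,e_m)(X,\nabla X)\,d\mu+I_{m,n}(X),$$
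where
$$I_{m,n}(X)=\int\partial_ha(h_n,e_m)\,\nabla_Xh_n\,d\mu .$$
Integrating by parts to remove $\nabla X$ from the first integral, and using Lemma \ref{l.bundles}(d), we obtain (c). Items (a) and (d) of the same lemma give
\begin{equation}\label{e.m}
|T_{m',n}(X)-T_{m,n}(X)|\le CA^n\theta^m\|X\|_{W^{1,1}}\qquad(m'\geq m).
\end{equation}

To vary $n$, put $b_n(x,e)=a(h_{n+1}(x),e)-a(h_n(x),e)$. By items (a) and (c) of Lemma~\ref{l.bundles},
$$\sup|b_n|+\|b_n\|_s\le C\theta^n .$$
The chain rule and an integration by parts give
\begin{align*}
I_{m,n+1}(X)-I_{m,n}(X)&=\int(\nabla_Xb_n)(x,e_m)\,d\mu\\
&=-\int b_n(x,e_m)\dive X\,d\mu-\int\partial b_n(x,e_m)\,\nabla_Xe_m\,d\mu .
\end{align*}
By Proposition~\ref{p.main}, this is at most $C\theta^n\|X\|_{W^{1,1}}$ in absolute value, \emph{uniformly in $m$}. The variation of the integral of $Q$ obeys the same bound. Summing, we get
\begin{equation}\label{e.n}
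|T_{m,n'}(X)-T_{m,n}(X)|\le C\theta^n\|X\|_{W^{1,1}}\qquad(n'\geq n).
\end{equation}
Since $I_{m,0}=0$, item (a) follows.

By \eqref{e.m} and \eqref{e.n}, whenever $m',m''\geq m$ and $n',n''\geq n$,
$$|T_{m',n'}(X)-T_{m'',n''}(X)|\le C(\theta^n+A^n\theta^m)\|X\|_{W^{1,1}} .$$
Choose $k$ with $A\theta^k\le\theta$. Taking $m=kn$ proves both the uniform convergence and (b).
\end{proof}

\begin{prop}\label{p.derivative}
Let $X$ be smooth and divergence free, and let $f_t=X_t\circ f$. Then $t\mapsto\La^u(f_t)$ is $C^1$ near $0$, with derivative $T^{f_t}(X)$.
\end{prop}

\begin{proof}
For $g\in\cU$, let
$$L_N(g)=\int\log\omega_0(Dg^N\bv_x)\,d\mu(x),$$
where $\bv_x$ is an orthonormal basis of $E_0(x)$. By \eqref{e.a}, replacing $\omega_0$ with $\omega_\infty$ changes the integrand by a bounded amount. Hence \eqref{e.tau} gives $L_N(g)/N\to\La^u(g)$.

Fix a small $t$ and put $g=f_t$, so that $f_{t+\varepsilon}=X_\varepsilon\circ g$. Since $g$ is $C^2$, we can differentiate $L_N(X_\varepsilon\circ g)$ at $\varepsilon=0$ under the integral. The result is a sum of $N$ terms, one for each occurrence of $X_\varepsilon$. The $m$-th term is
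$$\int\frac d{d\varepsilon}\Big|_{\varepsilon=0}\log\omega_0\big(D(g^n\circ X_\varepsilon\circ g^m)\,\bv_x\big)\,d\mu(x),\qquad n=N-m .$$

By \eqref{e.R}, $(g^n)^*\omega_0=R\,\omega_n$ for a positive $C^1$ function $R$. Also, $Dg^m\bv_x$ is a basis of $e_m(g^mx)$. So the integrand is the value at $g^mx$ of
$$X(\log R)+\cL_{X,n}(\cdot,e_m).$$
The measure $\mu$ is invariant under $g$, and $\int X(\log R)\,d\mu=0$ because $\dive X=0$. Therefore
$$\frac d{dt}\,\frac{L_N(f_t)}N=\frac1N\sum_{m=1}^NT^{f_t}_{m,N-m}(X).$$
The right-hand side is continuous in $t$. By Proposition~\ref{p.limit}, it converges uniformly to $T^{f_t}(X)$. The proposition follows.
\end{proof}

\section{Critical points}\label{s.critical}

We now take $g=f$ and establish two properties of the functional $T$. The first describes how it transforms under $f$.

\begin{lemm}\label{l.law}
For every $C^1$ vector field $X$,
$$T(f_*X)-T(X)=-\int\log R_\infty\,\dive X\,d\mu .$$
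\end{lemm}

\begin{proof}
The field $f_*X$ is $C^1$, and its flow is $f\circ X_t\circ f^{-1}$. If $\bv$ is a basis of $e_m(x)$, then $Df\,\bv$ is a basis of $e_{m+1}(fx)$. So \eqref{e.R} gives
\begin{align*}
\cL_{f_*X,n}(fx,e_{m+1}(fx))&=\frac d{dt}\Big|_{t=0}\log\omega_n(Df\,DX_t\,\bv)\\
&=X(\log R_n)(x)+\cL_{X,n+1}(x,e_m(x)).
\end{align*}
Integrating, we find
$$T_{m+1,n}(f_*X)=T_{m,n+1}(X)-\int\log R_n\,\dive X\,d\mu .$$
It remains to let $m,n\to\infty$.
\end{proof}

The second property is that the exact part of $T$ comes from a continuous function. For a smooth function $w$, let $Gw$ be the solution of $\dive\nabla Gw=w-\int w\,d\mu$ with zero mean. To a linear functional $D$ on vector fields we associate its \emph{potential} $p_D$, the linear functional on smooth functions given by
$$\langle p_D,w\rangle=D(\nabla Gw).$$
We identify functions with functionals by means of $\mu$.

\begin{lemm}\label{l.potential}
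The potential of $T$ is a continuous function.
\end{lemm}

\begin{proof}
Fix $q\in(d,\infty)$, with conjugate exponent $q'$. Suppose that a functional $D$ satisfies
$$|D(X)|\le\alpha\|X\|_{W^{1,1}}\quad\text{and}\quad|D(X)|\le\beta\|X\|_{L^1}.$$
The first bound and the elliptic estimate $\|Gw\|_{W^{2,q'}}\le C_q\|w\|_{L^{q'}}$ give $\|p_D\|_{L^q}\le C_q\alpha$.

By the second bound, $D$ is represented by a vector field $\zeta$ with $\|\zeta\|_{L^\infty}\le\beta$. Then $p_D$ has zero mean and solves $\dive\nabla p_D=-\dive\zeta$. The elliptic estimate for this equation gives $\|p_D\|_{W^{1,q}}\le C_q\beta$.

By the Gagliardo--Nirenberg inequality, $p_D$ is continuous and
$$\|p_D\|_{C^0}\le C_q\,\alpha^{1-d/q}\beta^{d/q}.$$

Now write $T=T_{0,0}+\sum_{n\geq0}\big(T_{k(n+1),n+1}-T_{kn,n}\big)$. By Proposition~\ref{p.limit}, the above applies to $T_{0,0}$. It also applies to the $n$-th term of the series, with $\alpha=C\theta^n$ and $\beta=CA^{(k+1)n}$. Choose $q$ so large that
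$$\theta^{1-d/q}A^{(k+1)d/q}<1 .$$
Then the series of potentials converges uniformly, and its sum is $p_T$.
\end{proof}

\begin{prop}\label{p.functional}
For each $*\in\{s,c,u\}$ there is a linear functional $D^*$ on $C^1$ vector fields such that:
\begin{enumerate}
\item[(a)] $|D^*(X)|\le C\|X\|_{W^{1,1}}$, and the potential of $D^*$ is continuous;
\item[(b)] if $X$ is smooth and divergence free, then $t\mapsto\La^*(X_t\circ f)$ is $C^1$ near $0$, and its derivative at $0$ is $D^*(X)$;
\item[(c)] $D^*(f_*X)-D^*(X)=-\int\log J^*\,\dive X\,d\mu$ for every $X$.
\end{enumerate}
\end{prop}

\begin{proof}
For a continuous function $\varphi$, let $\ell_\varphi(X)=\int\varphi\dive X\,d\mu$. This functional satisfies (a) and vanishes on divergence free fields. Since $\dive(f_*X)=(\dive X)\circ f^{-1}$, it also satisfies $\ell_\varphi(f_*X)=\ell_{\varphi\circ f}(X)$.

For $*=u$, take $D^u=T+\ell_\tau$, with $\tau$ as in \eqref{e.tau}. The three properties follow from Propositions \ref{p.limit} and \ref{p.derivative} and Lemmas \ref{l.law} and \ref{l.potential}.

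For $*=s$, let $D^s$ be the functional $D^u$ of the center bunched diffeomorphism $f^{-1}$. It satisfies (a). The inverse of $X_t\circ f$ is conjugate, by a volume preserving diffeomorphism, to $X_{-t}\circ f^{-1}$. So
$$\La^s(X_t\circ f)=-\La^u(X_{-t}\circ f^{-1}),$$
which gives (b). The logarithm of the unstable Jacobian of $f^{-1}$ is $-\log J^s\circ f^{-1}$. Hence property (c) for $f^{-1}$, applied to the field $f_*X$, reads
$$D^s(X)-D^s(f_*X)=\int\log J^s\,\dive X\,d\mu .$$
This is (c) for $D^s$.

Finally, since $f$ preserves $\mu$, there is a continuous function $\tau'$ with
$$\log J^s+\log J^c+\log J^u=\tau'\circ f-\tau' .$$
Then $D^c=-D^s-D^u-\ell_{\tau'}$ has the three properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.critical}]
The first item is Proposition~\ref{p.functional}(b).

Suppose that $D^*$ vanishes on smooth divergence free fields, and let $p$ be its potential. For a smooth field $X$, the field $X-\nabla G(\dive X)$ is smooth and divergence free. Therefore
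$$D^*(X)=D^*\big(\nabla G(\dive X)\big)=\int p\,\dive X\,d\mu .$$
By the bound in Proposition~\ref{p.functional}(a), this identity extends to all $C^1$ fields. In particular it holds for $f_*X$. Proposition~\ref{p.functional}(c) now gives
$$\int\big(\log J^*+p\circ f-p\big)\dive X\,d\mu=0$$
for every smooth $X$.

Every smooth function of zero mean is a divergence. So the continuous function $\log J^*+p\circ f-p$ is constant. Its integral is $\La^*(f)$.
\end{proof}

\section{Removing the zero exponent}\label{s.removing}

\begin{proof}[Proof of Corollary~\ref{c.periodic}]
Let $x$ be a periodic point of $f$, of period $N$. Let $H$ be the endomorphism of $T_xM$ that is zero on $E^s$, the identity on $E^c$, and multiplication by $-\dim E^c/\dim E^u$ on $E^u$. It has zero trace.

Take a chart centered at $x$ in which $\mu$ is Lebesgue measure, and which contains no other point of the orbit. The linear field $H$ is divergence free, so its contraction with the volume form is exact. Cutting off a primitive, we obtain a smooth divergence free field $Y$, supported in the chart, with $Y(x)=0$ and $DY(x)=H$.

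For small $t$, the map $Y_t\circ f$ has the same periodic orbit as $f$, with the same splitting along it. The average of $\log J^c$ over this orbit has changed by $t\dim E^c/N$. So there is a volume preserving, center bunched $g$, arbitrarily $C^r$-close to $f$, for which this average is non-zero.

If $\La^c(g)\neq0$, we are done. If $\La^c(g)=0$, then $\log J^c$ cannot equal $\La^c(g)+p-p\circ g$ for a continuous $p$, as one sees by summing over the periodic orbit. By Theorem~\ref{t.critical}, there is a smooth divergence free field $X$ such that $t\mapsto\La^c(X_t\circ g)$ has non-zero derivative at $0$. Thus $\La^c(X_t\circ g)\neq0$ for all small $t\neq0$. As $X$ is smooth, $X_t\circ g\to g$ in the $C^r$ topology.
\end{proof}

For the main theorem we need three known results. They concern volume preserving partially hyperbolic $C^r$ diffeomorphisms with one-dimensional center, for $r\in\{2,3,\dots,\infty\}$.
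\begin{enumerate}
\item The accessible ones form a $C^1$-open \cite{Di} and $C^r$-dense \cite{HHU} set.
\item The accessible ones are ergodic \cite{HHU,BW}.
\item A $C^r$-generic one has a dense set of periodic points. This is a consequence of the conservative $C^r$ closing lemma of Gan and Shi \cite{GS}. We only use that those with at least one periodic point are $C^r$-dense.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $\mathcal O$ be the set of diffeomorphisms in our space that are accessible and satisfy $\La^c\neq0$. It is $C^1$-open, by the first result above and the continuity of $\La^c$.

By the first and third results, every non-empty $C^r$-open set contains an accessible diffeomorphism with a periodic point. Its center is one-dimensional, so it is center bunched. By Corollary~\ref{c.periodic}, it is a $C^r$-limit of volume preserving diffeomorphisms with $\La^c\neq0$, and these are eventually accessible. So $\mathcal O$ is $C^r$-dense.

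Let $f\in\mathcal O$. It is ergodic, so its center exponent equals $\La^c(f)\neq0$ almost everywhere. The other exponents are non-zero by partial hyperbolicity. All positive iterates of $f$ are accessible, hence ergodic. By Pesin's theorem \cite{Pe}, a volume preserving $C^2$ diffeomorphism with no zero exponent, all of whose positive iterates are ergodic, is Bernoulli.
\end{proof}

\section{Critical points in dimension three}\label{s.three}

We use the following theorem of Bonatti and Zhang \cite{BZ}. Let $f$ be a transitive partially hyperbolic diffeomorphism of a closed $3$-manifold, and suppose that for some $K>1$,
\begin{equation}\label{e.neutral}
K^{-1}\le\|Df^n|_{E^c(x)}\|\le K\qquad\text{for all }x\in M,\ n\in\ZZ .
\end{equation}
Then, up to finite lifts and iterates, $f$ is topologically conjugate to a skew product by rotations over a linear Anosov map of $\TT^2$, or to the time-one map of a transitive topological Anosov flow.

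\begin{proof}[Proof of Corollary~\ref{c.three}]
By Theorem~\ref{t.critical}, there is a continuous function $p$ with
$$\log\|Df^n|_{E^c(x)}\|=n\La^c(f)+p(x)-p(f^nx)\qquad\text{for all }x\in M,\ n\in\ZZ .$$
If $\La^c(f)\neq0$, the center is uniformly contracted or uniformly expanded, and $f$ is Anosov. If $\La^c(f)=0$, then \eqref{e.neutral} holds, and the theorem of Bonatti and Zhang applies.
\end{proof}

\begin{rema}
Suppose that $\pi_1(M)$ is not virtually solvable, that $f$ is as in Corollary~\ref{c.three}, and that no finite lift of an iterate of $f$ is homotopic to the identity. The ergodic anomalous examples of \cite{BGP} are of this kind. Then none of the alternatives of the corollary can occur. So there is a smooth divergence free field $X$ for which $t\mapsto\La^c(X_t\circ f)$ is strictly increasing near $0$.

In particular, if such an $f$ has $\La^c(f)=0$, then it is approximated along a single smooth flow both by diffeomorphisms with $\La^c>0$ and by diffeomorphisms with $\La^c<0$. The example of \cite{BPP} satisfies \eqref{e.neutral}, but it is neither transitive nor conservative, so there is no conflict with it.
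\end{rema}

\begin{thebibliography}{BGHP}

\bibitem[ACW]{ACW} A.~Avila, S.~Crovisier and A.~Wilkinson, Diffeomorphisms with positive metric entropy, \emph{Publ. Math. IH\'ES} 124 (2016).

\bibitem[BB]{BB} A.~Baraviera and C.~Bonatti, Removing zero Lyapunov exponents, \emph{Ergodic Theory Dynam. Systems} 23 (2003).

\bibitem[BFP]{BFP} T.~Barthelm\'e, S.~Fenley and R.~Potrie, Collapsed Anosov flows and self orbit equivalences, arXiv:2008.06547.

\bibitem[BDV]{BDV} C.~Bonatti, L.~D\'iaz and M.~Viana, \emph{Dynamics beyond uniform hyperbolicity}, Springer, 2005.

\bibitem[BGHP]{BGHP} C.~Bonatti, A.~Gogolev, A.~Hammerlindl and R.~Potrie, Anomalous partially hyperbolic diffeomorphisms III: abundance and incoherence, \emph{Geom. Topol.} 24 (2020).

\bibitem[BGP]{BGP} C.~Bonatti, A.~Gogolev and R.~Potrie, Anomalous partially hyperbolic diffeomorphisms II: stably ergodic examples, \emph{Invent. Math.} 206 (2016).

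\bibitem[BPP]{BPP} C.~Bonatti, K.~Parwani and R.~Potrie, Anomalous partially hyperbolic diffeomorphisms I: dynamically coherent examples, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).

\bibitem[BZ]{BZ} C.~Bonatti and J.~Zhang, Transitive partially hyperbolic diffeomorphisms with one-dimensional neutral center, \emph{Sci. China Math.} 63 (2020).

\bibitem[BM]{BM} J.~Bowden and T.~Massoni, Topological invariance of Liouville structures for taut foliations and Anosov flows, with an appendix by T.~Barthelm\'e, S.~Fenley and R.~Potrie, arXiv:2510.15325.

\bibitem[BW]{BW} K.~Burns and A.~Wilkinson, On the ergodicity of partially hyperbolic systems, \emph{Ann. of Math.} 171 (2010).

\bibitem[Di]{Di} P.~Didier, Stability of accessibility, \emph{Ergodic Theory Dynam. Systems} 23 (2003).

\bibitem[Do]{Do} D.~Dolgopyat, On differentiability of SRB states for partially hyperbolic systems, \emph{Invent. Math.} 155 (2004).

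\bibitem[FP]{FP} S.~Fenley and R.~Potrie, Partially hyperbolic diffeomorphisms, ergodicity, and transverse foliations in dimension 3, arXiv:2510.15176.

\bibitem[GS]{GS} S.~Gan and Y.~Shi, $C^r$-closing lemma for partially hyperbolic diffeomorphisms with 1D-center bundle, \emph{Invent. Math.} (2022).

\bibitem[GL]{GL} S.~Gou\"ezel and C.~Liverani, Banach spaces adapted to Anosov systems, \emph{Ergodic Theory Dynam. Systems} 26 (2006).

\bibitem[Go]{Go} N.~Gourmelon, Adapted metrics for dominated splittings, \emph{Ergodic Theory Dynam. Systems} 27 (2007).

\bibitem[HPS]{HPS} M.~Hirsch, C.~Pugh and M.~Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[Ma]{Ma} K.~Marin, $C^r$-density of (non-uniform) hyperbolicity in partially hyperbolic symplectic diffeomorphisms, \emph{Comment. Math. Helv.} 91 (2016).

\bibitem[Pe]{Pe} Ya.~Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, \emph{Russian Math. Surveys} 32 (1977).

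\bibitem[PS]{PS} Ya.~Pesin and Ya.~Sinai, Gibbs measures for partially hyperbolic attractors, \emph{Ergodic Theory Dynam. Systems} 2 (1982).

\bibitem[HHU]{HHU} F.~Rodriguez Hertz, M.~A.~Rodriguez Hertz and R.~Ures, Accessibility and stable ergodicity for partially hyperbolic diffeomorphisms with 1D-center bundle, \emph{Invent. Math.} 172 (2008).

\bibitem[Ru1]{Ru1} D.~Ruelle, Differentiation of SRB states, \emph{Comm. Math. Phys.} 187 (1997).

\bibitem[Ru2]{Ru2} D.~Ruelle, Perturbation theory for Lyapunov exponents of a toral map: extension of a result of Shub and Wilkinson, \emph{Israel J. Math.} 134 (2003).

\bibitem[SVV]{SVV} R.~Saghin, P.~Valenzuela-Henr\'iquez and C.~H.~V\'asquez, Regularity with respect to the parameter of Lyapunov exponents for diffeomorphisms with dominated splitting, \emph{Mem. Amer. Math. Soc.} (2024).

\bibitem[SW]{SW} M.~Shub and A.~Wilkinson, Pathological foliations and removable zero exponents, \emph{Invent. Math.} 139 (2000).

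\end{thebibliography}

\end{document}
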